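\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathbb J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eul}{\mathrm e}
\newcommand{\imu}{\mathrm i}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\title[Sobolev Regularity for Planar Bellman Equations]{Optimal Sobolev Regularity for Bellman Equations in the Plane}
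\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of $F(D^2u)=0$ in two variables, where $F$ is convex and uniformly elliptic but need not be differentiable. We prove that $u\in H^s_{\loc}$ for every $s<\frac72$, and that this fails for $s=\frac72$. More generally, for $1\leq p\leq2$ all solutions belong to $W^{s,p}_{\loc}$ exactly when $s<3+\frac1p$, and for $p=1$ we reach the endpoint space $B^4_{1,\infty}$. For $p>2$ the same range is valid outside a discrete set. None of these exponents depends on the ellipticity constants. Without convexity, there is no estimate of any order $s>3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and a summary of the results}
Let $F$ be a convex function on the real symmetric $2\times2$ matrices which is uniformly elliptic, that is,
\begin{equation}\label{eqn:elliptic}
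\lambda\tr N\leq F(M+N)-F(M)\leq\Lambda\tr N\qquad\text{whenever }N\geq0,
\end{equation}
with constants $0<\lambda<\Lambda$. We are interested in the interior smoothness of viscosity solutions of
\begin{equation}\label{eqn:main}
F(D^2u)=0\qquad\text{in }B_1\subset\R^2 .
\end{equation}
Since $F$ is a supremum of affine functions, \eqref{eqn:main} is the general \emph{Bellman equation} $\sup_a(L_au-c_a)=0$ with constant coefficients. Subtracting a multiple of $|x|^2$ from $u$, we assume throughout that $F(0)=0$. Concave operators are covered by changing the sign of $u$.

Solutions are of class $C^{2,\alpha}$ for some $\alpha>0$, by Nirenberg \cite{Nirenberg} in the plane and by Evans \cite{Evans} and Krylov \cite{Krylov} in every dimension. If $F$ is smooth, Schauder theory then gives $u\in C^\infty$. A Bellman operator, however, is in general only Lipschitz, and the linearized equation has discontinuous coefficients. The optimal regularity of solutions is posed as an open question in \cite[Section 4.5]{FRO}, and again in \cite{FR}. These references discuss H\"older spaces. We consider the question in the Sobolev scale.

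\begin{problem}\label{prb:1}
Given $p\geq1$, find all $s$ such that every solution of every equation \eqref{eqn:main} belongs to $W^{s,p}_{\loc}(B_1)$.
\end{problem}

We solve Problem \ref{prb:1} for $1\leq p\leq2$. In the spaces $H^s=W^{s,2}$ the answer is as follows.

\begin{theorem}\label{thm:pre}
Let $0<\lambda<\Lambda$.
\begin{enumerate}[(i)]
\item Let $0\leq s<\frac72$. There is $C=C(s,\lambda,\Lambda)$ such that every bounded solution of \eqref{eqn:main} satisfies
\[
\|u\|_{H^s(B_{1/2})}\leq C\|u\|_{L^\infty(B_1)} .
\]
\item There are a convex $F$ satisfying \eqref{eqn:elliptic} and a bounded solution of \eqref{eqn:main} with $u\notin H^{\frac72}(B_{1/2})$.
\end{enumerate}
\end{theorem}

\subsection{The threshold}
It is well known that third derivatives can jump where the maximizing operator changes (see \cite{CDS,FRO}). The following example fixes the largest range one can hope for.

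\begin{example}\label{example:threshold}
Let $F(M)=\max\{\lambda M_{11}+\lambda M_{22},\,\Lambda M_{11}+\lambda M_{22}\}$ and
\[
u(x)=x_1^2x_2-\frac13x_2^3-\frac{\Lambda-\lambda}{3\lambda}(x_2)_+^3 .
\]
Then $u_{11}=2x_2$ and $\lambda\Delta u=-2(\Lambda-\lambda)(x_2)_+$, so that $F(D^2u)=0$. The derivative $u_{222}$ takes two different constant values on the two sides of $\{x_2=0\}$. Hence $u\notin W^{3+\frac1p,p}(U)$ for every $p\in[1,\infty)$ and every disc $U$ meeting this line.
\end{example}

A general convex operator may have infinitely many edges and vertices, and the edges may be dense. Our results say that for $p\leq2$ they cause no further loss.

\subsection{Main results in full}
For a disc $B$, $0<s<5$ and $1\leq p<\infty$, we use the Besov norm
\[
\|u\|_{B^s_{p,\infty}(B)}=\|u\|_{L^p(B)}+\sup_{h\neq0}|h|^{-s}\|\Delta_h^5u\|_{L^p(B\cap(B-5h))},
\]
where $\Delta_hu(x)=u(x+h)-u(x)$. Recall that $B^s_{p,\infty}(B)\hookrightarrow W^{s',p}(B)$ for $0\leq s'<s$ (see \cite[Chapter 3]{Triebel}).

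\begin{theorem}\label{thm:main}
Let $F$ be convex and satisfy \eqref{eqn:elliptic}, and let $u$ be a bounded solution of \eqref{eqn:main}. Let $p\in[1,\infty)$ and $0\leq s<3+\frac1p$. The following holds, with constants depending only on $\lambda$, $\Lambda$ and the exponents.
\begin{enumerate}[(i)]
\item We have $\|u\|_{B^4_{1,\infty}(B_{1/2})}\leq C\|u\|_{L^\infty(B_1)}$.
\item If $p\leq2$, then $\|u\|_{W^{s,p}(B_{1/2})}\leq C\|u\|_{L^\infty(B_1)}$.
\item If $u\in C^{2,\alpha}(\overline{B_{3/4}})$ with $\alpha\in(0,1]$, and if $s<2+\alpha+\frac2p$, then
\[
\|u\|_{W^{s,p}(B_{1/2})}\leq C\|u\|_{C^{2,\alpha}(\overline{B_{3/4}})} .
\]
\item There is a set $\Sigma\subset B_1$, depending on $u$, $F$, $s$ and $p$, which has no accumulation point in $B_1$ and is such that $u\in W^{s,p}_{\loc}(B_1\setminus\Sigma)$. If $F$ is of class $C^1$, or is the maximum of two affine functions, one can take $\Sigma=\emptyset$.
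\end{enumerate}
\end{theorem}

We add some comments on the four statements.
\begin{itemize}
\item[(i)] This is an endpoint estimate. By Example \ref{example:threshold}, the space $B^4_{1,\infty}$ cannot be replaced by $W^{4,1}$.
\item[(ii)] Together with Example \ref{example:threshold}, this solves Problem \ref{prb:1} for $p\leq2$ and proves Theorem \ref{thm:pre}. By Sobolev embedding, $D^3u\in L^q_{\loc}$ for all $q<4$, however large $\Lambda/\lambda$ is. Convexity is needed for any gain beyond order $3$ (see Proposition \ref{prop:nonconvex}).
\item[(iii)] The two conditions on $s$ correspond to two kinds of singularity: a jump of $D^3u$ along a curve, and a point at which $u$ is homogeneous of degree $2+\alpha$. The full range $s<3+\frac1p$ is obtained as soon as $\alpha\geq1-\frac1p$.
\item[(iv)] For large $p$, only isolated points can obstruct the full range. The range is again optimal, because Example \ref{example:threshold} is singular along a line.
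\end{itemize}
We do not determine the largest $p$ for which (ii) holds. Nor do we treat higher dimensions or a variable right-hand side.

\subsubsection*{Organization of the proof of Theorem \ref{thm:main}}
Part (i) is proved in Section \ref{sec:L1}. Section \ref{sec:decay} contains two decay estimates for the Hessian, Propositions \ref{prop:flat} and \ref{prop:half}. In Section \ref{sec:Lp}, the first of them yields (iii) and (iv), and the second reduces (ii) to (iii). Section \ref{sec:failure} deals with nonconvex operators.

\subsection{Comparison to the literature on Bellman equations}
For two operators, Brezis and Evans \cite{BE} obtained interior $H^3$ and $C^{2,\alpha}$ regularity in all dimensions. In the plane, Caffarelli, De Silva and Savin \cite{CDS} improved this to the optimal H\"older class $C^{2,1}$. Fern\'andez-Real \cite{FR} recently constructed homogeneous solutions of finite Bellman equations whose Hessian is not Lipschitz, so that $C^{2,1}$ regularity fails for general convex equations.

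For general uniformly elliptic operators there is a $W^{3,\epsilon}$ estimate with a small $\epsilon>0$ \cite{ASS}. In the plane more is known, because the gradients of the first derivatives of $u$ are, up to a reflection, quasiregular maps \cite{Nirenberg}. This gives $u\in W^{3,2}_{\loc}$. By Astala's theorem \cite{Astala} it also gives $u\in W^{3,q}_{\loc}$ for $q$ below a bound which tends to $2$ as $\Lambda/\lambda\to\infty$. Explicit H\"older exponents, depending on the ellipticity, can be found in \cite{Goffi}. These results do not use convexity, and by Proposition \ref{prop:nonconvex} they cannot be extended beyond order $3$ in that generality. To our knowledge, no estimate in $W^{s,p}$ with $s>3$ and $p\geq1$ was available for general convex operators. Theorem \ref{thm:main}(i) can be seen as an analogue of the bounded variation estimate of Brezis and Kinderlehrer \cite{BK} for the obstacle problem.

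Several of our tools are classical. The sign of the error in linearizing a convex operator is the starting point of \cite{Evans,Krylov}. Lemma \ref{lem:besov} follows the polynomial approximation method of Campanato and Caffarelli (see \cite[Chapter 8]{CC}). In Section \ref{sec:decay} we use the hodograph transform and Pr\"ufer angles. We also use the fact that derivatives of solutions of a translation invariant Beltrami equation are quasiregular, which is exploited for instance in \cite{ACFJK}. The passage from a Liouville theorem to an estimate is the scaling argument of \cite{Simon}, in the form given in \cite{Serra}.

\subsection{Outline of the argument}
We write the equation as $\frac12\Delta u+\Phi(f)=0$, where $f=2u_{zz}$ is the trace-free part of the Hessian and $\Phi$ is a convex function on $\R^2$. The smoothness of $u$ is governed by the quantity $\beta(x,r)$ which measures how far $\Phi(f)$ is from an affine function of $f$ on $B_r(x)$. To obtain $u\in B^{2+\mu}_{p,\infty}$, we need $\|\beta(\cdot,r)\|_{L^p}\lesssim r^\mu$.

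The map $f$ is quasiregular, so its components solve a linear equation $\cL v=0$ in divergence form. By convexity, $\nu=\cL(\Phi(f))$ is a positive measure. Harnack's inequality then gives
\[
\beta(x,r)\lesssim\nu(B_{2r}(x)),
\]
and integration in $x$ settles the case $p=1$.

If $f$ were Lipschitz, we would also have $\beta\lesssim r$, and interpolation would finish the proof. We show instead that $f$ is almost Lipschitz at each scale at which it sees little of the Monge--Amp\`ere measure of $\Phi$. This measure is finite. As a result, if $f\in C^\alpha$, the points at which the scale $r$ is exceptional have $\nu$-measure $O(r^\alpha|\log r|)$. For $p=2$ they are harmless provided that $\alpha$ can be taken arbitrarily close to $\frac12$, whatever the ellipticity constants. We prove this by reducing to a conical $\Phi$, where it becomes a statement on the rotation of solutions of a $2\times2$ linear ODE.

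\section{Preliminaries}

We identify $\R^2$ with $\C$, and write $a\cdot b$ for the real scalar product and $a\wedge b=a_1b_2-a_2b_1$. Matrices carry the operator norm. We fix
\[
k=\frac{\Lambda-\lambda}{\Lambda+\lambda},\qquad K=\frac1{1-k},
\]
and denote by $\cC_k$ the set of convex $k$-Lipschitz functions $\Phi:\R^2\to\R$. Constants in the statements below depend only on $k$ and on the exponents involved.

\subsection{Reduction of the equation}
For $\Phi\in\cC_k$ and $y\in\R^2$ we put
\[
Y(y)=\begin{pmatrix}y_1&-y_2\\-y_2&-y_1\end{pmatrix},\qquad M_\Phi(y)=Y(y)-\Phi(y)I .
\]
The eigenvalues of $Y(y)$ are $\pm|y|$.

\begin{lemma}\label{lem:reduction}
If $F$ is convex and satisfies \eqref{eqn:elliptic}, then $\{F=0\}=M_\Phi(\R^2)$ for some $\Phi\in\cC_k$.
\end{lemma}
\begin{proof}
Let $\Phi(y)$ be the unique zero of the decreasing function $t\mapsto F(Y(y)-tI)$. The epigraph of $\Phi$ is the convex set $\{(y,t):F(Y(y)-tI)\leq0\}$. Suppose that $d=\Phi(y')-\Phi(y)>0$, and let $\rho=|y-y'|$. The eigenvalues of $M_\Phi(y)-M_\Phi(y')$ are $d\pm\rho$, so \eqref{eqn:elliptic} gives $0\geq\lambda(d+\rho)-\Lambda(\rho-d)_+$. This forces $d\leq k\rho$.
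\end{proof}

By \cite[Theorem 6.6]{CC}, a bounded solution of \eqref{eqn:main} is of class $C^2$, and
\begin{equation}\label{eqn:EK}
\|u\|_{C^2(B_{7/8})}\leq C\|u\|_{L^\infty(B_1)} .
\end{equation}
From now on, a \emph{solution} is therefore a pair $(\Phi,u)$ with $\Phi\in\cC_k$, $u\in C^2$ and
\begin{equation}\label{eqn:reduced}
\tfrac12\Delta u+\Phi(f)=0,\qquad\text{where }f=2u_{zz}=\tfrac12(u_{11}-u_{22})-\imu u_{12} .
\end{equation}
Equivalently, $D^2u=M_\Phi(f)$. We write the left-hand side of \eqref{eqn:reduced} as $F_\Phi(D^2u)$. For $|\xi|\leq k$, the linear operator
\[
L_\xi u=\tfrac12\Delta u+\xi\cdot(2u_{zz})
\]
has a coefficient matrix with eigenvalues $\frac12(1\pm|\xi|)$. Hence $F_\Phi$ is convex and uniformly elliptic for every $\Phi\in\cC_k$.

\subsection{Quasiregular maps}
A continuous map $g\in W^{1,2}_{\loc}(\Omega;\C)$ is \emph{$K$-quasiregular} if $|Dg|^2\leq KJ_g$ almost everywhere, where $J_g=\det Dg$. It is $K$-quasiconformal if it is also injective. Since $J_g=|Dg|(|Dg|-2|g_{\bar z}|)$, the distortion inequality follows from
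\begin{equation}\label{eqn:qr}
|g_{\bar z}|\leq\tfrac k2|Dg| .
\end{equation}
We use the following facts (see \cite[Chapters 3 and 5]{AIM}).
\begin{itemize}
\item[(Q1)] Locally uniform limits of $K$-quasiregular maps are $K$-quasiregular.
\item[(Q2)] A nonconstant $K$-quasiregular map on a domain has the form $\Pi\circ\chi$, with $\Pi$ holomorphic and $\chi$ $K$-quasiconformal. If the domain is $\C$, then $\chi(\C)=\C$ and $c|z|^{1/K}\leq|\chi(z)|\leq c^{-1}|z|^K$ for large $|z|$ and some $c>0$.
\item[(Q3)] Quasiconformal maps are differentiable almost everywhere, preserve null sets, and have quasiconformal inverses.
\end{itemize}

To a $K$-quasiregular map $g$ we attach the operator $\cL=\diver(\cA\nabla\,\cdot\,)$, where $\cA=J_g(Dg^TDg)^{-1}$ if $J_g>0$ and $\cA=I$ otherwise. The matrix $\cA$ is symmetric with eigenvalues in $[K^{-1},K]$, and $\cA\,Dg^T=\adj Dg$. Piola's identity thus gives
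\begin{equation}\label{eqn:piola}
\cL(\Psi(g))=\diver\big(\adj Dg\;\nabla\Psi(g)\big)=(\Delta\Psi)(g)\,J_g\qquad\text{for }\Psi\in C^\infty(\R^2).
\end{equation}
In particular, the components of $g$ solve $\cL v=0$. They satisfy the Caccioppoli, local boundedness and H\"older estimates of \cite[Chapter 8]{GT}, with constants depending only on $K$.

\begin{lemma}\label{lem:mass}
Let $w$ be continuous and of class $W^{1,2}$ near $\overline{B_{2r}}$, with $\cL w\geq0$. Then the measure $\cL w$ satisfies $(\cL w)(B_r)\leq C\osc_{B_{2r}}w$.
\end{lemma}
\begin{proof}
Choose $\phi\in C_c^\infty(B_{2r})$ with $\phi=1$ on $B_r$ and $\|\nabla\phi\|_{L^2}\leq C$, which is possible in dimension two. Caccioppoli's inequality for the nonnegative subsolution $w-\inf_{B_{2r}}w$ gives $\|\phi\nabla w\|_{L^2}\leq C\osc_{B_{2r}}w$. It remains to note that $(\cL w)(B_r)\leq-2\int\phi\,\cA\nabla w\cdot\nabla\phi$.
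\end{proof}

\subsection{Approximation and compactness}

\begin{lemma}\label{lem:approx}
Let $(\Phi,u)$ be a solution near a closed disc $\overline B$, and let $\Phi_j$ be mollifications of $\Phi$. There are smooth solutions $(\Phi_j,u_j)$ in $B$ with $u_j\to u$ in $C^2_{\loc}(B)$. Moreover, $f$ is $K$-quasiregular.
\end{lemma}
\begin{proof}
The Dirichlet problem $F_{\Phi_j}(D^2u_j)=0$ in $B$, $u_j=u$ on $\partial B$, has a solution in $C^\infty(B)\cap C(\overline B)$ \cite[Chapter 9]{CC}. Since $\Phi_j\to\Phi$ uniformly, the comparison principle shows that $u_j\to u$ uniformly. The Evans--Krylov estimate upgrades this to $C^2_{\loc}(B)$. Differentiating \eqref{eqn:reduced} gives $\partial_{\bar z}f_j=-\partial_z(\Phi_j(f_j))$. As $|\partial_zw|=\frac12|\nabla w|$ for real $w$, the maps $f_j$ satisfy \eqref{eqn:qr}. We conclude by (Q1).
\end{proof}

To a solution we associate the oscillation and the Monge--Amp\`ere measure
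\[
\omega(x,r)=\sup_{B_r(x)}|f-f(x)|,\qquad\kappa(E)=|\partial\Phi(E)| .
\]
Note that $\kappa(\R^2)\leq\pi k^2$. Suppose that $m=\omega(x,r)\in(0,\infty)$, and let $T$ be the second-order Taylor polynomial of $u$ at $x$. The \emph{rescaling at $(x,r)$} is the solution
\[
\tilde u(z)=\frac{(u-T)(x+rz)}{mr^2},\qquad\tilde\Phi(y)=\frac{\Phi(f(x)+my)-\Phi(f(x))}m .
\]
It satisfies $\tilde\omega(0,\rho)=\omega(x,\rho r)/m$ and $\tilde\kappa(E)=\kappa(f(x)+mE)$. It is \emph{normalized}, by which we mean that $\tilde u$, $\nabla\tilde u$, $D^2\tilde u$ and $\tilde\Phi$ vanish at the origin.

\begin{lemma}\label{lem:compact}
Let $\Omega$ be $B_1$ or $\C$. Let $(\Phi_j,u_j)$ be normalized solutions on discs exhausting $\Omega$, and suppose that the $f_j$ are locally uniformly bounded. Along a subsequence, $\Phi_j\to\Phi$ locally uniformly, $u_j\to u$ in $C^2_{\loc}(\Omega)$ and $\kappa_j\to\kappa$ weakly, where $(\Phi,u)$ is a normalized solution in $\Omega$.
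\end{lemma}
\begin{proof}
By the H\"older estimate, the $f_j$ are locally equicontinuous, and hence so are the Hessians $M_{\Phi_j}(f_j)$. We apply the Arzel\`a--Ascoli theorem. The Monge--Amp\`ere measure is weakly continuous under locally uniform convergence \cite[Chapter 2]{Figalli}.
\end{proof}

\section{Regularity in $L^1$}\label{sec:L1}

\subsection{The linearization error}
Let $(\Phi,u)$ be a solution, and let $\cL$ be the operator attached to $f$. If $\Phi_j$ are mollifications of $\Phi$, then $\cL(\Phi_j(f))\geq0$ by \eqref{eqn:piola}, and $\Phi_j(f)\rightharpoonup\Phi(f)$ in $W^{1,2}_{\loc}$. Therefore
\[
\nu=\cL(\Phi(f))
\]
is a nonnegative Radon measure. We define
\[
\beta(x,r)=\min_{|\xi|\leq k}\ \osc_{B_r(x)}\big(\Phi(f)-\xi\cdot f\big)=\min_{|\xi|\leq k}\ \osc_{B_r(x)}L_\xi u .
\]
The choice $\xi=0$ shows that
\begin{equation}\label{eqn:beta-trivial}
\beta(x,r)\leq2\omega(x,r).
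\end{equation}

\begin{proposition}\label{prop:beta}
If $(\Phi,u)$ is a solution near $\overline{B_{2r}(x)}$, then
\[
\beta(x,r)\leq C\nu(B_{2r}(x)).
\]
\end{proposition}
\begin{proof}
Write $B=B_{2r}(x)$ and $w=\Phi(f)$. Let $v\in W^{1,2}_0(B)$ be such that $\cL(w+v)=0$. Then $v$ is continuous in $B$, and $v\geq0$ because $w$ is a subsolution. Let $\varphi\in W^{1,2}_0(B)$ solve $-\cL\varphi=1$. By \cite[Theorem 8.16]{GT} and scaling, $0\leq\varphi\leq Cr^2$. Approximating $\varphi$ by test functions with the same bounds, we find
\[
\int_Bv=\int_B\cA\nabla v\cdot\nabla\varphi=-\int_B\cA\nabla w\cdot\nabla\varphi\leq Cr^2\nu(B).
\]
Hence there is $x_1\in B_r(x)$ with $v(x_1)\leq C\nu(B)$. Choose $\xi\in\partial\Phi(f(x_1))$ and set
\[
b=\Phi(f)-\Phi(f(x_1))-\xi\cdot(f-f(x_1)).
\]
Then $|\xi|\leq k$, $b\geq0$ and $b(x_1)=0$. Since $\cL(\xi\cdot f)=0$, the function $b+v$ is a nonnegative solution of $\cL(b+v)=0$ in $B$. Harnack's inequality \cite[Theorem 8.20]{GT} gives
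\[
\beta(x,r)\leq\sup_{B_r(x)}b\leq\sup_{B_r(x)}(b+v)\leq C(b+v)(x_1)\leq C\nu(B).\qedhere
\]
\end{proof}

\subsection{Polynomial approximation}

\begin{lemma}\label{lem:besov}
Let $p\in[1,\infty)$ and $\mu\in(0,2]$. Let $(\Phi,u)$ be a solution in $B_8$ with $|u|\leq1$, and suppose that $\|\beta(\cdot,r)\|_{L^p(B_1)}\leq Hr^\mu$ for $0<r\leq\frac13$. Then
\[
\|\Delta_h^5u\|_{L^p(B_1)}\leq C(1+H)|h|^{2+\mu}\qquad\text{for }|h|\leq1 .
\]
\end{lemma}
\begin{proof}
Let $E(x,r)=r^{-2}\min_\Pi\sup_{B_r(x)}|u-\Pi|$, where $\Pi$ runs over the polynomials of degree at most $4$. We claim that
\begin{equation}\label{eqn:campanato}
E(x,\eta r)\leq C_0\eta^3E(x,r)+C_0\eta^{-2}\beta(x,r)\qquad\text{for }0<\eta\leq\tfrac12 .
\end{equation}
Write $E=E(x,r)$ and $\beta=\beta(x,r)$, and let $\Pi$ realize $E$. Choose $|\xi|\leq k$ and $c\in\R$ with $|L_\xi u-c|\leq\beta$ in $B_r(x)$. Let $v$ solve $L_\xi v=c$ in $B_r(x)$ with $v=u$ on the boundary. The maximum principle gives $|u-v|\leq Cr^2\beta$. Since $L_\xi^3(v-\Pi)=0$, the function $v-\Pi$ is polyharmonic after a linear change of variables. Interior estimates yield
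\[
\sup_{B_{r/2}(x)}|D^5v|\leq Cr^{-5}\sup_{B_r(x)}|v-\Pi|\leq Cr^{-3}(E+\beta).
\]
On $B_{\eta r}(x)$, the fourth-order Taylor polynomial of $v$ at $x$ thus differs from $u$ by at most $C\eta^5r^2(E+\beta)+Cr^2\beta$. This proves \eqref{eqn:campanato}.

Fix $\eta$ with $C_0\eta\leq\frac12$. The function $\mathcal E(r)=r^{-\mu}\|E(\cdot,r)\|_{L^p(B_1)}$ satisfies $\mathcal E(\eta r)\leq\frac12\mathcal E(r)+CH$, and $\mathcal E\leq C$ on $[\frac\eta3,\frac13]$. Hence $\mathcal E\leq C(1+H)$ on $(0,\frac13]$. Since $\Delta_h^5$ annihilates polynomials of degree $4$, we have $|\Delta_h^5u(x)|\leq C|h|^2E(x,5|h|)$. This gives the claim for $|h|\leq\frac1{15}$. For larger $h$ it follows from $|u|\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
We cover $B_{1/2}$ by finitely many discs of radius $\frac1{32}$ centered in $B_{1/2}$. Translations, dilations and multiplication of $u$ by a positive constant preserve the class of solutions. In view of \eqref{eqn:EK}, it therefore suffices to estimate $\Delta_h^5u$ on $B_1$ for a solution in $B_8$ with $|u|,|f|\leq1$. Lemma \ref{lem:mass} gives $\nu(B_2)\leq C$. By Proposition \ref{prop:beta} and Fubini's theorem,
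\[
\int_{B_1}\beta(x,r)\dd x\leq C\int_{B_1}\nu(B_{2r}(x))\dd x\leq Cr^2\nu(B_2)\leq Cr^2\qquad\text{for }r\leq\tfrac13 .
\]
We apply Lemma \ref{lem:besov} with $p=1$ and $\mu=2$.
\end{proof}

\section{Decay of the Hessian}\label{sec:decay}

\subsection{Operators with small curvature}
We begin with the case in which the graph of $\Phi$ is a cylinder. For the maximum of two linear functions, the next lemma is the $C^{2,1}$ estimate of \cite{CDS}.

\begin{lemma}\label{lem:cylinder}
Let $(\Phi,u)$ be a solution in $B_1$ with $|f|\leq1$ and $\kappa=0$. Then $|Df|\leq C_1$ in $B_{1/2}$, where $C_1=C_1(k)$.
\end{lemma}
\begin{proof}
The domain of the Legendre transform $\Phi^*$ is convex, and its interior lies in the null set $\partial\Phi(\R^2)$ \cite[Section 23]{Rockafellar}. The domain is therefore contained in a line $\{\xi\cdot e=c\}$ with $|e|=1$. Since $\Phi=\Phi^{**}$, we obtain
\begin{equation}\label{eqn:cylinder}
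\Phi(y+te)=\Phi(y)+ct\qquad\text{for }y\in\R^2,\ t\in\R .
\end{equation}
Mollification preserves \eqref{eqn:cylinder}. By Lemma \ref{lem:approx}, it suffices to treat smooth solutions in $B_{7/8}$ with $|f|\leq2$.

Near a point at which $Df\neq0$ we have $J_f>0$, so $f$ has a smooth local inverse $Z=Z(y)$. The form $2\,\mathrm du_z=f\dd z-\Phi(f)\dd\bar z$ is closed. In the variable $y$ this reads $\mathrm dy\wedge\mathrm dZ=\mathrm d\Phi\wedge\mathrm d\bar Z$, that is,
\begin{equation}\label{eqn:hodograph}
Z_{\bar y}=\Phi_y\overline{Z_y}-\Phi_{\bar y}\overline{Z_{\bar y}} .
\end{equation}
This system is linear over $\R$. Since $|\Phi_y|=|\Phi_{\bar y}|\leq\frac k2$, each of its smooth solutions satisfies \eqref{eqn:qr}. By \eqref{eqn:cylinder}, its coefficients are constant in the direction $e$. Hence $\partial_eZ$ solves \eqref{eqn:hodograph} as well, and is $K$-quasiregular. It follows that the nonvanishing map $(\partial_eZ)\circ f=(Df)^{-1}e$ is $K^2$-quasiregular on $\{Df\neq0\}$. The same is true of its complex reciprocal
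\[
G=\frac1{(Df)^{-1}e},\qquad\text{which satisfies}\qquad K^{-1}|Df|\leq|G|\leq|Df| .
\]

We set $G=0$ on $\{Df=0\}$. Then $G=\Gamma(Df)$, where $\Gamma$ is positively $1$-homogeneous and smooth on the matrices with positive determinant. Such a function is Lipschitz on the closed cone $\{N:|N|^2\leq K\det N\}$. Thus $G$ is locally Lipschitz, and $DG=0$ almost everywhere on $\{G=0\}$. Consequently $G$ is $K^2$-quasiregular in all of $B_{7/8}$. Local boundedness for $G$ and Caccioppoli's inequality for $f$ give
\[
\sup_{B_{1/2}}|Df|\leq K\sup_{B_{1/2}}|G|\leq C\|G\|_{L^2(B_{3/4})}\leq C\|Df\|_{L^2(B_{3/4})}\leq C_1 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:flat}
For every $\theta\in(0,1)$ there are $\eta,\delta\in(0,\frac12)$ with the following property. If $(\Phi,u)$ is a solution near $\overline{B_r(x)}$, then
\[
\kappa\big(B_{\omega(x,r)/\delta}(f(x))\big)\leq\delta\quad\Longrightarrow\quad\omega(x,\eta r)\leq\eta^\theta\omega(x,r).
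\]
\end{proposition}
\begin{proof}
Fix $\eta<\frac12$ with $C_1\eta<\eta^\theta$, and suppose that no $\delta$ works. After rescaling, we have normalized solutions in $B_1$ with $|f_j|\leq1$, $\kappa_j(B_j)\leq\frac1j$ and $\omega_j(0,\eta)>\eta^\theta$. The limit provided by Lemma \ref{lem:compact} satisfies $|f|\leq1$, $\kappa=0$ and $\omega(0,\eta)\geq\eta^\theta$. This contradicts Lemma \ref{lem:cylinder}.
\end{proof}

\subsection{Conical operators}
Suppose that $\Phi\in\cC_k$ is positively $1$-homogeneous. We parametrize the curve $\{\det=-1\}$ on the cone $M_\Phi(\R^2)$ by the Lipschitz map
\[
\gamma(t)=M_\Phi(y(t)),\qquad y(t)=\frac{\eul^{\imu t}}{\sqrt{1-\Phi(\eul^{\imu t})^2}} .
\]
Since $\det\gamma$ is constant, $\gamma^{-1}\gamma'$ is trace-free. We may therefore write
\[
\gamma^{-1}\gamma'=\J A(t),\qquad\J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\]
with $A$ symmetric and bounded. Using $\gamma^{-1}=Y(y)+\Phi(y)I$ and $|y'|\geq|y|\geq1$, we compute
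\[
\tr A=2\,y\wedge y'=2|y|^2>0,\qquad\det A=-\det\gamma'=|y'|^2-|(\Phi\circ y)'|^2\geq1-k^2 .
\]
Thus $A$ is uniformly positive definite. We study the system
\begin{equation}\label{eqn:ode}
X'=\sigma\gamma^{-1}\gamma'X=\sigma\J AX .
\end{equation}
The argument $\Theta$ of a nonzero solution satisfies
\begin{equation}\label{eqn:argument}
\Theta'=\sigma\,A(t)\eul^{\imu\Theta}\cdot\eul^{\imu\Theta},
\end{equation}
so it is increasing when $\sigma>0$.

\begin{lemma}\label{lem:rotation}
If $\sigma>2$, every nonzero solution of \eqref{eqn:ode} satisfies $\Theta(2\pi)-\Theta(0)>2\pi$.
\end{lemma}
\begin{proof}
\textbf{Step 1: reductions.}
It suffices to prove that
\begin{equation}\label{eqn:rotation}
\Theta(2\pi)-\Theta(0)\geq2\pi\qquad\text{for }\sigma=2 .
\end{equation}
Indeed, take the solutions of \eqref{eqn:argument} with parameters $\sigma$ and $2$ and the same initial value. Their difference $d$ satisfies $d'\geq c(\sigma-2)-C|d|$ with $c>0$, so $d(2\pi)>0$.

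Next, we average $\Phi$ over rotations against a smooth approximate identity. This produces homogeneous functions $\Phi_j\in\cC_k$ which are smooth away from $0$ and converge to $\Phi$ in $W^{1,1}$ on the unit circle. Then $A_j\to A$ in $L^1$, and the solutions of \eqref{eqn:ode} converge uniformly. In proving \eqref{eqn:rotation} we may thus assume that $\Phi$ is smooth away from $0$.

\textbf{Step 2: a moving frame.}
Since $\det\gamma=-1$, there are smooth vectors $\bp(t),\bq(t)$ with
\[
\gamma=\bp\otimes\bq+\bq\otimes\bp,\qquad\bp\wedge\bq=1 .
\]
Write $\bp'=a\bp+b\bq$ and $\bq'=c\bp-a\bq$. Then $\gamma'=2c\,\bp\otimes\bp+2b\,\bq\otimes\bq$, and $4bc=\det\gamma'<0$. Replacing $(\bp,\bq)$ by $(m\bp,\bq/m)$ multiplies $b$ by $m^2$ and $c$ by $m^{-2}$. We can therefore arrange that $b=-c$. This determines $(\bp,\bq)$ up to a common sign, so after one period the frame returns to itself up to sign.

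For $X\in\R^2$ let $P=\bp\cdot X$ and $Q=\bq\cdot X$. The map $X\mapsto(P,Q)$ has determinant $1$. From $\gamma\J AX=\gamma'X$ we see that $\J AX$ has coordinates $(-2cQ,2cP)$. Hence $2c(P^2+Q^2)=X\wedge\J AX=AX\cdot X$, which shows that $c>0$. The system $X'=\sigma\gamma^{-1}\gamma'X$ is invariant under reparametrization. We choose the parameter so that $c=1$, and call the new period $T$. Then
\[
\gamma''=4a(\bp\otimes\bp+\bq\otimes\bq)-4\gamma .
\]
Differentiating $F_\Phi(\gamma)=0$ twice and using convexity, we get $DF_\Phi(\gamma):\gamma''\leq0$. The matrix $DF_\Phi(\gamma)$ is positive definite, and $DF_\Phi(\gamma):\gamma=0$ by homogeneity. Therefore $a\leq0$.

In the moving frame, \eqref{eqn:ode} becomes
\[
P'=aP-(1+2\sigma)Q,\qquad Q'=(1+2\sigma)P-aQ .
\]
The argument $\phi$ of $P+\imu Q$ thus solves
\begin{equation}\label{eqn:pruefer}
\phi'=1+2\sigma+|a|\sin2\phi .
\end{equation}

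\textbf{Step 3: comparison with constant vectors.}
Let $\Psi_t(\Theta)$ be a continuous choice of the argument of $\bp(t)\cdot\eul^{\imu\Theta}+\imu\,\bq(t)\cdot\eul^{\imu\Theta}$. Each $\Psi_t$ is an increasing bijection of $\R$ with $\Psi_t(\Theta+2\pi)=\Psi_t(\Theta)+2\pi$. By Step 2, $\Psi_T=\Psi_0+n\pi$ for some $n\in\Z$. Constant vectors solve \eqref{eqn:ode} with $\sigma=0$. Hence the functions $\psi(t)=\Psi_t(\Theta)$, for fixed $\Theta$, are exactly the solutions of
\[
\psi'=1+|a|\sin2\psi .
\]
They cross the multiples of $\frac\pi2$ transversally and upwards. In particular $n\geq1$.

Define an increasing bijection $g$ of $\R$ by $g(\psi+\pi)=g(\psi)+3\pi$ and
\[
g(\psi)=\psi\quad\text{on }[0,\tfrac\pi2],\qquad g(\psi)=5\psi-2\pi\quad\text{on }[\tfrac\pi2,\pi].
\]
Away from the multiples of $\frac\pi2$ we have
\[
g'(\psi)\leq5,\qquad g'(\psi)\sin2\psi\leq\sin2g(\psi).
\]
On $(0,\frac\pi2)$ the second inequality is an identity. On $(\frac\pi2,\pi)$ it follows from $\sin2\psi<0$ and $|\sin10\psi|\leq5|\sin2\psi|$. Consequently $g\circ\psi$ is a subsolution of \eqref{eqn:pruefer} with $\sigma=2$.

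Now take a nonzero solution of \eqref{eqn:ode} with $\sigma=2$, and let $\phi(t)=\Psi_t(\Theta(t))$. Choose $\psi$ with $g(\psi(0))=\phi(0)$. By comparison,
\[
\Psi_0(\Theta(T))+n\pi=\phi(T)\geq g(\psi(0)+n\pi)=\Psi_0(\Theta(0))+3n\pi .
\]
Since $n\geq1$, this gives $\Theta(T)\geq\Theta(0)+2\pi$, which is \eqref{eqn:rotation}.
\end{proof}

\subsection{General operators}

\begin{lemma}\label{lem:liouville}
Let $\alpha\in(0,\frac12)$. If $(\Phi,u)$ is a solution in $\C$ with $f(z)=O(|z|^\alpha)$ at infinity, then $f$ is constant.
\end{lemma}
\begin{proof}
Suppose that $f$ is not constant. We may assume that the solution is normalized, and we write $\omega(R)=\omega(0,R)$. Constants in this proof may depend on $u$.

\textbf{Step 1: passage to a cone.}
By (Q2) and Liouville's theorem, $\omega(R)\to\infty$. Choose $R_j\geq j$ with $R_j^{-\alpha}\omega(R_j)\geq\frac12\sup_{R\geq j}R^{-\alpha}\omega(R)$. The rescalings at $(0,R_j)$ satisfy $\tilde\omega_j(1)=1$ and $\tilde\omega_j(R)\leq2R^\alpha$ for $R\geq1$. The functions $\tilde\Phi_j(y)=\Phi(\omega(R_j)y)/\omega(R_j)$ converge to the recession function of $\Phi$. By Lemma \ref{lem:compact}, we may therefore assume from the start that $\Phi$ is positively $1$-homogeneous.

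\textbf{Step 2: the hodograph equation.}
By (Q2) and the growth assumption, $f=\Pi\circ\chi$ with a polynomial $\Pi$ of degree $N\geq1$. Near infinity, $f$ is thus a connected $N$-sheeted covering. For large $\tau$ and $t\in\mathbb T=\R/2\pi N\Z$, we obtain an injective, locally quasiconformal map $Z(\tau,t)$ such that
\[
f(Z(\tau,t))=\eul^\tau y(t),\qquad\text{that is,}\qquad D^2u(Z(\tau,t))=\eul^\tau\gamma(t).
\]
Each loop $Z(\tau,\cdot)$ is a Jordan curve around the origin, so its winding number is $\pm1$. The growth assumption and (Q2) give
\begin{equation}\label{eqn:Z-growth}
c\,\eul^{\tau/\alpha}\leq|Z(\tau,t)|\leq C\eul^{K\tau} .
\end{equation}
By (Q3), the chain rule applies almost everywhere. It gives $D^3u[Z_\tau]=\eul^\tau\gamma$ and $D^3u[Z_t]=\eul^\tau\gamma'$. Since the tensor $D^3u$ is symmetric, it follows that $\gamma Z_t=\gamma'Z_\tau$. In other words,
\[
Z_\tau=\mathcal DZ,\qquad\mathcal D=-A^{-1}\J\partial_t .
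\]

\textbf{Step 3: the leading mode.}
The operator $\mathcal D$, with domain $H^1(\mathbb T;\R^2)$, is self-adjoint for the scalar product $\int_{\mathbb T}AX\cdot\tilde X\dd t$ and has compact resolvent. Let $(X_j)$ be an orthonormal basis of eigenfunctions, with eigenvalues $\sigma_j$. As $Z\in W^{1,2}_{\loc}$, testing the equation with $X_j$ shows that
\[
Z(\tau,\cdot)=\sum_jc_j\eul^{\sigma_j\tau}X_j
\]
with constants $c_j$. By \eqref{eqn:Z-growth}, $c_j=0$ when $\sigma_j>K$. Let $\sigma$ be the largest eigenvalue that occurs in the sum, and let $X=\sum_{\sigma_j=\sigma}c_jX_j$. The spectrum has no finite accumulation point, and the graph norm of $\mathcal D$ is equivalent to the $H^1$ norm. Hence $\eul^{-\sigma\tau}Z(\tau,\cdot)\to X$ in $H^1$, and thus uniformly, as $\tau\to\infty$.

The lower bound in \eqref{eqn:Z-growth} now gives $\sigma\geq1/\alpha>2$. The function $X$ is a nonzero solution of \eqref{eqn:ode}, so it vanishes nowhere. By uniform convergence, its winding number over $\mathbb T$ is $\pm1$. On the other hand, its argument is increasing and gains more than $2\pi$ already on $[0,2\pi]$, by Lemma \ref{lem:rotation}. This is a contradiction.
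\end{proof}

\begin{proposition}\label{prop:half}
Let $\alpha\in(0,\frac12)$. If $(\Phi,u)$ is a solution near $\overline{B_r(x)}$, then
\[
\omega(x,\rho r)\leq C\rho^\alpha\omega(x,r)\qquad\text{for }0<\rho\leq1 .
\]
\end{proposition}
\begin{proof}
Otherwise, there are normalized solutions near $\overline{B_1}$ with $\omega_j(0,1)=1$, and radii $\rho_j\leq1$ with $\rho_j^{-\alpha}\omega_j(0,\rho_j)\geq j$. We replace $\rho_j$ by a point of $[\rho_j,1]$ at which $\rho^{-\alpha}\omega_j(0,\rho)$ is maximal. The inequality persists and shows that $\rho_j\to0$. The rescalings at $(0,\rho_j)$ satisfy $\tilde\omega_j(0,1)=1$ and $\tilde\omega_j(0,R)\leq R^\alpha$ for $1\leq R\leq1/\rho_j$. Their limit from Lemma \ref{lem:compact} contradicts Lemma \ref{lem:liouville}.
\end{proof}

The exponent $\frac12$ is what the case $p=2$ requires. We do not claim that it is optimal.

\section{Regularity in $L^p$}\label{sec:Lp}

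The next lemma shows that $\nu$ gives little mass to the set where $f$ is close to a prescribed value. No bound on the number of preimages is needed.

\begin{lemma}\label{lem:level}
Let $(\Phi,u)$ be a solution in $B_8$ with $|f|\leq1$. For all $\zeta\in\R^2$ and $\ell>0$,
\[
\nu\big(B_2\cap\{|f-\zeta|<\ell\}\big)\leq C\ell\log(2+\ell^{-1}).
\]
\end{lemma}
\begin{proof}
Let $S=B_3\cap\{|f-\zeta|<2\ell\}$ and $\Psi(y)=\log(1+|y-\zeta|^2/\ell^2)$. Then
\[
\Delta\Psi(y)=\frac{4\ell^2}{(\ell^2+|y-\zeta|^2)^2},\qquad\osc_{B_1}\Psi\leq C\log(2+\ell^{-1}).
\]
By \eqref{eqn:piola} and Lemma \ref{lem:mass},
\[
\int_S|Df|^2\leq C\ell^2\int_{B_3}(\Delta\Psi)(f)\,J_f\leq C\ell^2\log(2+\ell^{-1}).
\]
Choose cutoff functions $\phi\in C_c^\infty(B_3;[0,1])$ and $\chi\in C_c^\infty(B_{2\ell}(\zeta);[0,1])$ with $\phi=1$ on $B_2$, $\chi=1$ on $B_\ell(\zeta)$ and $|\nabla\chi|\leq2/\ell$. The function $\phi\,\chi(f)$ is continuous, compactly supported and of class $W^{1,2}$, so it can be used to test $\nu$. This gives
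\begin{align*}
\int\phi\,\chi(f)\dd\nu&=-\int\cA\nabla(\Phi(f))\cdot\nabla(\phi\,\chi(f))\\
&\leq C\int_S\big(|Df|+\ell^{-1}|Df|^2\big)\leq C\ell+C\ell^{-1}\int_S|Df|^2 .\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:Lp}
Let $p\in(1,\infty)$, $\alpha\in(0,1]$ and $0<m<\min\{p-1,\alpha p\}$. Let $(\Phi,u)$ be a solution in $B_8$ with $|f|\leq1$ and $|f(x)-f(x')|\leq|x-x'|^\alpha$. Then
\[
\int_{B_1}\beta(x,r)^p\dd x\leq Cr^{2+m}\qquad\text{for }0<r\leq\tfrac13 .
\]
\end{proposition}
\begin{proof}
\textbf{Step 1: reduction to a weighted oscillation.}
For $r\leq1$ let
\[
\mathcal I(r)=\int_{B_2}\omega(x,r)^{p-1}\dd\nu(x).
\]
By Proposition \ref{prop:beta} and \eqref{eqn:beta-trivial}, $\beta(x,r)^p\leq C\omega(x,r)^{p-1}\nu(B_{2r}(x))$. Moreover, $\omega(x,r)\leq2\omega(x',3r)$ if $|x-x'|<2r$. Fubini's theorem yields
\[
\int_{B_1}\beta(x,r)^p\dd x\leq Cr^2\,\mathcal I(3r).
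\]
It remains to show that $\mathcal I(r)\leq Cr^m$.

\textbf{Step 2: the exceptional points.}
Choose $\theta\in(0,1)$ with $\theta(p-1)>m$, and take $\eta$ and $\delta$ from Proposition \ref{prop:flat}. For $j\geq0$ put $\ell_j=\eta^{j\alpha}/\delta$ and
\[
V_j=\big\{x\in B_2:\kappa\big(B_{\ell_j}(f(x))\big)>\delta\big\}.
\]
We use Chebyshev's inequality, Fubini's theorem, Lemma \ref{lem:level} and $\kappa(\R^2)\leq\pi$ to obtain
\begin{equation}\label{eqn:exceptional}
\nu(V_j)\leq\frac1\delta\int_{\R^2}\nu\big(B_2\cap\{|f-\zeta|<\ell_j\}\big)\dd\kappa(\zeta)\leq C(1+j)\eta^{j\alpha} .
\end{equation}

\textbf{Step 3: iteration.}
For every $x\in B_2$ we have $\omega(x,\eta^j)\leq\eta^{j\alpha}=\delta\ell_j$. If $x\notin V_j$, Proposition \ref{prop:flat} therefore gives $\omega(x,\eta^{j+1})\leq\eta^\theta\omega(x,\eta^j)$. On $V_j$ we use $\omega(x,\eta^{j+1})\leq\eta^{j\alpha}$ and \eqref{eqn:exceptional}. Altogether,
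\[
\mathcal I(\eta^{j+1})\leq\eta^{\theta(p-1)}\,\mathcal I(\eta^j)+C(1+j)\eta^{j\alpha p} .
\]
The numbers $a_j=\eta^{-jm}\mathcal I(\eta^j)$ thus satisfy $a_{j+1}\leq a_j+C(1+j)\eta^{j(\alpha p-m)}$, and $a_0\leq\nu(B_2)\leq C$. Hence they are bounded. Since $\mathcal I$ is nondecreasing, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)--(iv)]
We begin with (iii). By the covering argument used for (i), we may assume that $(\Phi,u)$ is as in Proposition \ref{prop:Lp} and that $|u|\leq1$. The case $p=1$ is contained in the proof of (i). For $p>1$ we apply Lemma \ref{lem:besov} with $\mu=(2+m)/p<2$, which gives a bound in $B^{2+\mu}_{p,\infty}$. As $m$ increases to $\min\{p-1,\alpha p\}$, the order $2+\mu$ increases to
\[
\min\Big\{3+\frac1p,\ 2+\alpha+\frac2p\Big\}.
\]
This proves (iii).

For (ii), note that $3+\frac1p\leq\frac52+\frac2p$ when $p\leq2$. We can therefore choose $\alpha\in(0,\frac12)$ with $s<2+\alpha+\frac2p$. Proposition \ref{prop:half}, the bound \eqref{eqn:EK} and the relation $D^2u=M_\Phi(f)$ give $\|u\|_{C^{2,\alpha}(\overline{B_{3/4}})}\leq C\|u\|_{L^\infty(B_1)}$. Now (ii) follows from (iii).

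For (iv), we may assume that $f$ is not constant, since otherwise $u$ is a polynomial. Choose $\theta\in(0,1)$ with $s<2+\theta+\frac2p$, and take $\delta$ from Proposition \ref{prop:flat}. Only finitely many points $\zeta$ satisfy $\kappa(\{\zeta\})\geq\delta$. Let $\Sigma$ be the set of their preimages under $f$. By (Q2), it has no accumulation point in $B_1$.

If $x_0\notin\Sigma$, some disc centered at $f(x_0)$ has $\kappa$-measure less than $\delta$. Since $f$ is continuous, the hypothesis of Proposition \ref{prop:flat} holds for all $x$ near $x_0$ and all $r$ below a fixed radius. Iterating its conclusion, we see that $u$ is of class $C^{2,\theta}$ near $x_0$. A rescaled version of (iii) then shows that $u\in W^{s,p}$ near $x_0$.

Finally, if $F$ is of class $C^1$, or is the maximum of two affine functions, then the same is true of $\Phi$. In both cases $\kappa$ has no atoms, so $\Sigma=\emptyset$.
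\end{proof}

\section{Failure of regularity without convexity}\label{sec:failure}

\begin{proposition}\label{prop:nonconvex}
For all $0<\lambda<\Lambda$ there are a function $F\in C^1$ satisfying \eqref{eqn:elliptic} and a solution $u\in C^3(\R^2)$ of $F(D^2u)=0$ such that $u\notin W^{s,p}(B_{1/2})$ for all $s>3$ and $p\geq1$.
\end{proposition}
\begin{proof}
Let $m(t)=\frac12+\frac14\sum_{j\geq1}j^{-2}\cos(2^jt)$. This function is continuous and takes values in $[0,1]$. If $\phi$ is a nonnegative, nonzero test function, the Fourier transform of $\phi m$ at $2^j$ has size comparable to $j^{-2}$ for large $j$. The Fourier transform of a function in $W^{\epsilon,1}(\R)$ is $O(|\xi|^{-\epsilon})$. Hence $m$ does not belong to $W^{\epsilon,1}$ on any interval, for any $\epsilon>0$.

Define $\psi$ by $\psi(0)=0$ and $\psi'=\lambda+(\Lambda-\lambda)m$, and choose $v$ with $\lambda v''(t)=\psi(2t)$. Then
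\[
F(M)=\psi(M_{11})+\lambda M_{22},\qquad u(x)=x_1^2x_2-v(x_2)
\]
satisfy \eqref{eqn:elliptic} and $F(D^2u)=0$. Since $u_{222}=-\frac2\lambda\psi'(2x_2)$, the claim follows.
\end{proof}

\end{document}
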